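\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\PP}{\mathbf P}

\title{The singularity probability of random polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $n$ homogeneous equations of degree $d$ in $n$ unknowns, with independent random $\pm1$ coefficients. How likely are they to have a nonzero complex solution? For $d=1$ this is the singularity problem for random sign matrices. We solve the problem asymptotically for every fixed $d\ge2$ and every finitely supported coefficient distribution. For example, the answer for quadratic equations with random signs is $(4+o(1))\binom n3(5/16)^n$. Our bounds are uniform in $d$, and also sharpen a theorem of Kozma and Zeitouni for fixed $n$. In addition, we show that $n-1$ equations with random signs have exactly $d^{n-1}$ distinct projective solutions, except with probability $O(d^{-cn})$. The proofs adapt the recursive anticoncentration method that Hunter, Kwan and Sauermann introduced for the permanent.
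\end{abstract}

\maketitle

\section{Introduction}

A system of $n$ homogeneous equations of degree $d$ in $n$ unknowns,
\begin{equation}\label{eq:system}
f_i(x)=\sum_{\alpha_1+\dots+\alpha_n=d}\xi_{i,\alpha}\,x_1^{\alpha_1}\cdots x_n^{\alpha_n}=0\qquad(i=1,\dots,n),
\end{equation}
is \emph{singular} if it has a solution $x\in\mathbb C^n\setminus\{0\}$, or equivalently if its \emph{resultant} vanishes. When $d=1$, the resultant is the determinant. Two basic facts of elimination theory are that a generic system is nonsingular, and that $n-1$ generic equations have exactly $d^{n-1}$ solutions up to scaling. Coefficients with a continuous distribution are almost surely generic. This paper asks whether coin flips are generic enough.

Let $P_{n,d}$ be the probability that \eqref{eq:system} is singular when its coefficients are independent uniform signs. The linear case has a long history. Koml\'os~\cite{Kom} proved that $P_{n,1}\to0$, Kahn, Koml\'os and Szemer\'edi~\cite{KKS} obtained an exponential bound, and Tikhomirov~\cite{Tik} showed that $P_{n,1}=(1/2+o(1))^n$. See \cite{JSS,HSW} for work on precise asymptotics. This line of research is guided by the belief that singularity is usually caused by a very small part of the matrix (see \cite[Section~2]{Vu}).

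Much less is known for nonlinear equations. Kozma and Zeitouni~\cite{KZ} treated a fixed number of unknowns, and showed that $P_{n,d}=O_n(1/d)$. Their theorem is used in the study of the distribution of solutions~\cite{BC}. Nguyen~\cite{Ngu} studied condition numbers of random systems in many unknowns, but only at real points. For fixed $d\ge2$ we are not aware of any earlier proof even that $P_{n,d}\to0$. The difficulty is easy to describe. In the linear case, $n-1$ equations typically leave one candidate solution for the last equation to avoid. In the nonlinear case they leave $d^{n-1}$ candidates, while the Littlewood--Offord inequality only gives a polynomially small probability for each.

Our first theorem gives an exponential bound, and in fact precise asymptotics.

\begin{theorem}\label{thm:signs}
There is an absolute constant $c>0$ such that $P_{n,d}=O(d^{-cn})$ for all $n,d\ge2$. Moreover,
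\[
P_{n,2}=(4+o(1))\binom n3\Big(\frac5{16}\Big)^n\quad\text{as }n\to\infty,
\]
and for odd $d\ge3$ and $n\ge2$,
\[
P_{n,d}=(1+o(1))\,n(n-1)\left(2^{-d-1}\binom{d+1}{(d+1)/2}\right)^n\quad\text{as }n+d\to\infty.
\]
\end{theorem}

The main terms come from the solutions $e_i\pm e_j\pm e_k$ and $e_i\pm e_j$, respectively. In particular, for fixed $n$ and odd $d$, the true order of magnitude in the Kozma--Zeitouni theorem is $d^{-n/2}$.

\subsection{General coefficient distributions}
Write $Q[X]=\sup_z\Pr[X=z]$. Call a random form \emph{$p$-random} if its coefficients, one for each monomial of its degree, are independent discrete complex random variables $\xi$ with $Q[\xi]\le p$. Let $|x|$ be the number of nonzero coordinates of $x$, and let
\[
D_s=\binom{s+d-1}{d}
\]
be the number of monomials of degree $d$ in $s$ variables. Our main theorem says that solutions with many nonzero coordinates are superexponentially unlikely.

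\begin{theorem}\label{thm:main}
For every $0<p<1$ there is $K_0$ such that the following holds for all $d\ge2$ and $n\ge K\ge K_0$. If $f_1,\dots,f_n$ are independent $p$-random forms of degree $d$ in $n$ variables, then
\[
\Pr[f_1,\dots,f_n\text{ have a common zero }x\text{ with }|x|\ge K]\le D_K^{-n/3000}.
\]
\end{theorem}

In general, only the constant in the exponent can be improved. Indeed, for random signs and even $D_K$, the vector $e_1+\dots+e_K$ is a solution with probability at least $(2D_K)^{-n/2}$. Theorem~\ref{thm:main} reduces the singularity problem in each fixed degree to a finite computation.

\begin{corollary}\label{cor:asymptotic}
Fix $d\ge2$ and a nonconstant, finitely supported random variable $\xi$. Let the coefficients in \eqref{eq:system} be independent copies of $\xi$. Then, as $n\to\infty$, the singularity probability is
\[
(a+o(1))\binom ns\beta^n.
\]
Here $\beta=\max_{x\ne0}\Pr[f_1(x)=0]$, the integer $s$ is the largest value of $|x|$ among the maximisers, and $a$ is the number of distinct events $\{f_1(x)=0\}$ given by maximisers with support $\{1,\dots,s\}$. None of $a,s,\beta$ depends on $n$ once $n$ is large.
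\end{corollary}

For example, if $\xi$ is uniform on $\{0,1\}$, then the singularity probability is $(1+o(1))n2^{-n}$ for every fixed $d\ge2$.

\subsection{The number of solutions}
By B\'ezout's theorem, $n-1$ forms with finitely many common projective zeros have $d^{n-1}$ of them, counted with multiplicity. We show that for random signs there are typically no multiple zeros.

\begin{theorem}\label{thm:bezout}
There is an absolute constant $c>0$ such that, for all $n,d\ge2$, the following holds with probability $1-O(d^{-cn})$. A system of $n-1$ forms of degree $d$ in $n$ variables, with independent uniform $\pm1$ coefficients, has exactly $d^{n-1}$ distinct common zeros in complex projective space.
\end{theorem}

The case $n=2$ concerns double roots of a random Littlewood polynomial, for which Peled, Sen and Zeitouni~\cite{PSZ} obtained much more precise estimates.

\subsection{Proof ideas}
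Hunter, Kwan and Sauermann~\cite{HKS} proved that the permanent of a random matrix is exponentially anticoncentrated. They compare a random row with a \emph{thinned} version of it, which is more likely to satisfy a given linear equation. They then move the thinned row into a deterministic part of the matrix. Taking a supremum over deterministic parts gives a recursion that gains a factor at each step.

We use their comparison inequality and the same kind of recursion. The resultant has no expansion into minors like that of the permanent, so our deterministic part is a \emph{projective variety} $V$ in which the solution is required to lie. We normalise probabilities by $\deg V$. A thinned equation $g$ is absorbed by replacing $V$ with $V\cap\{g=0\}$. By B\'ezout's theorem this costs a factor of $d$, but thinning gains a power of the number of monomials. After linearly many steps, the gain outweighs the $d^{n-1}$ candidate solutions.

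As in the swapping argument of Kahn, Koml\'os and Szemer\'edi~\cite{KKS}, we sort the points $x$ by the size of $Q[f_i(x)]$. The recursion works until this quantity is as small as the probability that $g$ vanishes on all of $V$. Here nonlinearity helps: vanishing on a variety of dimension $k$ imposes at least $k^2/2$ linear conditions on $g$. The points left over are therefore so anticoncentrated that a union bound is enough.

For Theorem~\ref{thm:bezout}, the recursion shows that every solution is likely to be a highly anticoncentrated point. We then rule out tangencies at such points, using the polynomial method of Ellenberg, Solymosi and Zahl~\cite{ESZ}.

\subsection{Further directions}
Is a single random sign form of fixed degree $d\ge3$ smooth with high probability as $n\to\infty$? This is the nonlinear analogue of the singularity problem for symmetric matrices. Our proof does not apply, because the partial derivatives are dependent. It would also be interesting to describe the constants in Corollary~\ref{cor:asymptotic} explicitly for random signs and even $d\ge4$.

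\subsection{Notation}
We write $u\lesssim v$ for $u=O(v)$, with subscripts listing the parameters on which the constant may depend. The degree $d$ is always at least $2$. Zeros of forms are points of complex projective space $\PP^{n-1}$. Note that $Q[f(x)]$ does not depend on the choice of homogeneous coordinates for $x$.

We use \emph{B\'ezout's inequality} in the following form. If $V$ is an irreducible projective variety of dimension $k\ge1$, and a form $h$ does not vanish on all of $V$, then the irreducible components of $V\cap\{h=0\}$ have dimension $k-1$ and total degree at most $\deg h\cdot\deg V$. By induction, the components of the common zero set of $j$ forms of degree $d$ have total degree at most $d^j$.

\section{A recursion over subvarieties}

We deduce Theorem~\ref{thm:main} from estimates for solutions that lie on a prescribed variety.

\begin{definition}\label{def:F}
Let $f_1,\dots,f_m$ be independent $p$-random forms of degree $d$ in $s$ variables, and let $\Omega\subseteq\PP^{s-1}$ be any set. For $0\le k\le s-1$, put
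\[
F_\Omega(m,k)=\sup_V\frac{\Pr[f_1,\dots,f_m\text{ have a common zero in }V\cap\Omega]}{\deg V},
\]
where $V$ ranges over the irreducible subvarieties of $\PP^{s-1}$ of dimension $k$.
\end{definition}

\begin{theorem}\label{thm:recursion}
Let $s$ be sufficiently large in terms of $p$, and let $\rho\ge\exp(-D_s^{3/4})$. Suppose there is a $p$-random form $f$ of degree $d$ such that every $x\in\Omega$ satisfies $|x|=s$ and $Q[f(x)]\ge\rho$. Then for $0.9(s-1)\le k\le s-1$,
\[
F_\Omega(m,k)\le\frac{D_s^{-1/25}}{\rho}\,F_\Omega(m,k-1).
\]
\end{theorem}

The recursion ends with the following simpler estimate.

\begin{proposition}\label{prop:easy}
Suppose that $\Pr[f_i(x)=0]\le\rho$ for all $i$ and all $x\in\Omega$. Then for $0\le k\le\min(m,s-1)$,
\[
F_\Omega(m,k)\le\binom mk d^k\rho^{m-k}.
\]
\end{proposition}

Both statements are proved in Section~\ref{sec:thin}. To apply them we need some facts about the numbers $D_s$.

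\begin{fact}\label{fact:D}
For $s\ge2$ we have $D_s\ge s^2/2$, and $D_{k+1}\ge D_s^{k/(s-1)}$ for $0\le k\le s-1$. Also, for every $A\in\mathbb N$, if $s$ is sufficiently large in terms of $A$, then $D_s\ge d^A$ for all $d\ge2$.
\end{fact}

\begin{proof}
The first claim holds because $D_s\ge\binom{s+1}2$. For the second, the ratio $D_{k+1}/D_k=(k+d)/k$ decreases with $k$, so $\log D_{k+1}$ is concave in $k$, and it vanishes at $k=0$. For the third, if $d\ge(A+1)!$ and $s\ge A+2$ then $D_s\ge d^{A+1}/(A+1)!\ge d^A$. The first claim covers the finitely many remaining values of $d$.
\end{proof}

So, for large $s$, any constant and any fixed power of $d$ can be absorbed into an arbitrarily small power of $D_s$. We do this below without further comment.

We also record two general bounds. First, $f(x)$ is a sum of $D_{|x|}$ nonconstant independent terms. The Kolmogorov--Rogozin inequality (or Theorem~\ref{thm:HKS} below with $\ell=2$) therefore gives
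\begin{equation}\label{eq:LO}
Q[f(x)]\lesssim_p D_{|x|}^{-1/2}
\end{equation}
for every $p$-random form $f$. Second, consider $m\ge n-1$ independent $p$-random forms in $n$ variables. Let $\Omega$ be a set of points with $|x|=s$, on which $\Pr[f_i(x)=0]\le\rho$ for all $i$. Applying Proposition~\ref{prop:easy} with $V=\PP^{s-1}$ to each possible support gives
\begin{equation}\label{eq:sparse}
\Pr[f_1,\dots,f_m\text{ have a common zero in }\Omega]\le\binom ns\binom m{s-1}d^{s-1}\rho^{m-s+1}.
\end{equation}

The next proposition is the main consequence of the recursion. It only uses $n-1$ equations, which will matter for Theorem~\ref{thm:bezout}.

\begin{proposition}\label{prop:structured}
In the setting of Theorem~\ref{thm:main}, with $K_0$ sufficiently large, put $N=D_n$ and $\rho(x)=\max_{i\le n}Q[f_i(x)]$. With probability at least $1-D_K^{-n/2500}$, every common zero $x$ of $f_1,\dots,f_{n-1}$ satisfies $|x|<K$ or $\rho(x)\le N^{-n}$.
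\end{proposition}

\begin{proof}[Proof given Theorem~\ref{thm:recursion} and Proposition~\ref{prop:easy}]
For $K\le s\le n/2$, the bounds \eqref{eq:LO} and \eqref{eq:sparse} show that a common zero with $|x|=s$ exists with probability at most
\[
(4d)^n\big(O_p(D_s^{-1/2})\big)^{n/2}\le D_K^{-n/5}.
\]
These values of $s$ contribute at most $D_K^{-n/6}$ in total.

Now fix a support of size $s>n/2$, and restrict all the forms to these $s$ variables. Fact~\ref{fact:D} gives $N\le D_s^3$ and $n\le3D_s^{1/2}$, so
\[
N^{-n}/2\ge\exp(-D_s^{3/4}).
\]
Every point with this support and with $\rho(x)>N^{-n}$ lies in one of the sets
\[
\Omega=\{x\in\PP^{s-1}:|x|=s,\ \ 2^{-j}<Q[f_i(x)]=\rho(x)\le2^{1-j}\},
\]
where $1\le i\le n$ and $1\le j\le\lceil n\log_2N\rceil$. Fix $i$ and $j$, and put $r=\lfloor(s-1)/10\rfloor\ge n/25$. Apply Theorem~\ref{thm:recursion} $r$ times with $\rho=2^{-j}$, and then Proposition~\ref{prop:easy} with $\rho=2^{1-j}\le1$. This yields
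\begin{align*}
F_\Omega(n-1,s-1)&\le\big(2^jD_s^{-1/25}\big)^rF_\Omega(n-1,s-1-r)\\
&\le\big(2^jD_s^{-1/25}\big)^r(2d)^n\big(2^{1-j}\big)^{n-s+r}\le(4d)^nD_s^{-r/25}\le(4d)^nN^{-n/1875}.
\end{align*}
There are at most $2^nn\lceil n\log_2N\rceil$ choices for the support, $i$ and $j$. So the total contribution from $s>n/2$ is at most $N^{-n/2000}$. Since $N\ge D_K$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:easy} with $V=\PP^{n-1}$, the probability that all $n$ forms have a common zero with $\rho(x)\le N^{-n}$ is at most $nd^{n-1}N^{-n}\le N^{-n/2}$. Together with Proposition~\ref{prop:structured}, this gives the bound $D_K^{-n/2500}+N^{-n/2}\le D_K^{-n/3000}$.
\end{proof}

\section{Proof of the recursion}\label{sec:thin}

We start with Proposition~\ref{prop:easy}. Cutting a variety by one random equation at a time is a familiar argument; see for example \cite{KZ,Poo}.

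\begin{proof}[Proof of Proposition~\ref{prop:easy}]
If $k=0$ then $V$ is a point, and the bound follows from independence. If $k=m$ then the bound is at least $1$. For $0<k<m$ we use induction on $m$. Fix $V$, which we may assume meets $\Omega$. The form $f_m$ vanishes on all of $V$ with probability at most $\rho$. Otherwise, it cuts $V$ into components of dimension $k-1$ and total degree at most $d\deg V$. Conditioning on $f_m$ therefore gives
\[
F_\Omega(m,k)\le\rho\,F_\Omega(m-1,k)+d\,F_\Omega(m-1,k-1),
\]
and Pascal's identity completes the induction.
\end{proof}

The gain in Theorem~\ref{thm:recursion} comes from the following relative anticoncentration inequality. It is the case $\gamma=1$ of \cite[Corollary~3.6]{HKS}.

\begin{theorem}[Hunter, Kwan and Sauermann]\label{thm:HKS}
Let $X_1,\dots,X_D$ be independent discrete random variables with $Q[X_i]\le p<1$, and let $X_1',\dots,X_D'$ be independent copies of them. Let $2\le\ell<(1-p)D/8$, and let $I$ be an independent uniformly random $\ell$-element subset of $\{1,\dots,D\}$. Then
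\[
Q[X_1+\dots+X_D]\le C_p\sqrt{\ell/D}\cdot\Pr\Big[\sum_{i\in I}(X_i-X_i')=0\Big],
\]
where $C_p$ depends only on $p$.
\end{theorem}

The variables in \cite{HKS} are real. The complex case follows, because the countably many possible values span a $\mathbb Q$-vector space that embeds $\mathbb Q$-linearly into $\mathbb R$.

Given a $p$-random form $f=\sum_\alpha\xi_\alpha x^\alpha$ of degree $d$ in $s$ variables, define its \emph{$\ell$-thinning} to be
\[
g=\sum_{\alpha\in I}(\xi_\alpha'-\xi_\alpha'')x^\alpha.
\]
Here $I$ is a uniformly random set of $\ell$ of the $D_s$ monomials, and $\xi_\alpha',\xi_\alpha''$ are copies of $\xi_\alpha$. All these choices are independent of each other and of everything else. Theorem~\ref{thm:HKS} says that $g$ is relatively likely to vanish at a given point. The next lemma says that it is still very unlikely to vanish on a large variety.

\begin{lemma}\label{lem:vanish}
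If $V\subseteq\PP^{s-1}$ is irreducible of dimension $k$, then
\[
\Pr[g\text{ vanishes on all of }V]\le\exp\big(-(1-p)\ell D_{k+1}/D_s\big).
\]
\end{lemma}

\begin{proof}
Some $k+1$ coordinates are algebraically independent on the affine cone over $V$. The set $B$ of the $D_{k+1}$ monomials of degree $d$ in these coordinates is then linearly independent on $V$. Condition on $I$ and on the coefficients of $g$ outside $B$. At most one choice of the remaining coefficients makes $g$ vanish on $V$, and it has probability at most $p^{|I\cap B|}$. Finally, apply Maclaurin's inequality to the $D_s$ numbers that equal $p$ on $B$ and $1$ elsewhere. This gives $\mathbb E\,p^{|I\cap B|}\le(1-(1-p)|B|/D_s)^\ell$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recursion}]
Put $D=D_s$, $\ell=\lceil D^{0.9}\rceil$ and $\eta=C_p\sqrt{\ell/D}$. As $s$ is large, Theorem~\ref{thm:HKS} applies to this $\ell$, and $2\eta d\le D^{-1/25}$. In particular $\eta\le1/2$. Let $g$ be the $\ell$-thinning of $f$, and fix an irreducible variety $V$ of dimension $k$.

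By Fact~\ref{fact:D} we have $D_{k+1}\ge D^{0.9}$. So, by Lemma~\ref{lem:vanish}, $g$ vanishes on all of $V$ with probability at most $\exp(-(1-p)D^{0.8})\le\rho$. On the other hand, every monomial is nonzero at every $x\in\Omega$, so Theorem~\ref{thm:HKS} gives $\Pr[g(x)=0]\ge\rho/\eta$. Hence
\begin{equation}\label{eq:cut}
\Pr[g(x)=0\text{ and }g|_V\not\equiv0]\ge\frac\rho{2\eta}\qquad\text{for every }x\in\Omega.
\end{equation}

For a set $W$, let $\mathcal Z(W)$ be the event that $f_1,\dots,f_m$ have a common zero in $W\cap\Omega$. Let $q$ be the probability that both $g|_V\not\equiv0$ and $\mathcal Z(V\cap\{g=0\})$ hold. We estimate $q$ in two ways.

First reveal $f_1,\dots,f_m$. If $\mathcal Z(V)$ holds, choose a common zero $x\in V\cap\Omega$ and apply \eqref{eq:cut}. This shows that $q\ge(\rho/2\eta)\Pr[\mathcal Z(V)]$.

Alternatively, first reveal $g$. If $g|_V\not\equiv0$, then $V\cap\{g=0\}$ is now a fixed union of irreducible varieties of dimension $k-1$, with total degree at most $d\deg V$. So $q\le d\deg V\cdot F_\Omega(m,k-1)$.

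Comparing the two bounds and taking the supremum over $V$ gives $F_\Omega(m,k)\le(2\eta d/\rho)F_\Omega(m,k-1)$, as required.
\end{proof}

\section{Sparse solutions}

In this section we prove Corollary~\ref{cor:asymptotic} and Theorem~\ref{thm:signs}.

\begin{proof}[Proof of Corollary~\ref{cor:asymptotic}]
Let $\mathcal A_x$ be the set of possible outcomes of $f_1$ that vanish at $x$. Each support gives rise to finitely many sets $\mathcal A_x$. So $\beta_t=\max_{|x|=t}\Pr[f_1\in\mathcal A_x]$ exists, and it does not depend on $n\ge t$. We have $\beta_t\le Q[\xi]<1$, and $\beta_t\to0$ by \eqref{eq:LO}. Also $\max(\beta_1,\beta_2)>0$, since every binary form has a zero. Thus $a,s,\beta$ are well defined and $0<\beta<1$.

Choose $K>\max(s,K_0)$ with $D_K^{-1/3000}<\beta$. By Theorem~\ref{thm:main}, solutions with $|x|\ge K$ contribute $o(\beta^n)$.

The points with $|x|<K$ give $O(n^K)$ distinct sets $\mathcal A_x$. Call such a set \emph{extremal} if it has probability $\beta$. A nonempty set $\mathcal A_x$ determines the support of $x$, because changing the coefficient of $x_i^d$ takes a member out of $\mathcal A_x$ if and only if $x_i\ne0$. So there are $(a+o(1))\binom ns$ extremal sets.

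Every non-extremal set has probability less than $\beta$, and so does every intersection of two distinct extremal sets. These events involve at most $2K$ variables, so their probabilities belong to a finite set that does not depend on $n$. They are therefore at most some fixed $\beta'<\beta$. By the Bonferroni inequalities, the probability that one of our sets contains all of $f_1,\dots,f_n$ is
\[
(a+o(1))\binom ns\beta^n+O\big(n^{2K}(\beta')^n\big).\qedhere
\]
\end{proof}

From now on all coefficients are uniform signs. We write $f$ for one such form, and $\rho(x)=Q[f(x)]$. Put $b_D=2^{-D}\binom D{\lfloor D/2\rfloor}\le D^{-1/2}$. This sequence is nonincreasing, and for even $D$ we have $b_{D+1}<b_D$ and $b_D\ge(2D)^{-1/2}$.

\begin{fact}[Erd\H os~\cite{Erd}]\label{fact:erdos}
If $c_1,\dots,c_D$ are nonzero complex numbers, then $Q[\sum\pm c_j]\le b_D$. If $D$ is even, then $\Pr[\sum\pm c_j=0]=b_D$ if and only if the $c_j$ are equal up to sign.
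\end{fact}

Indeed, after changing signs we may assume that the $c_j$ lie in an open half-plane bounded by a line through $0$. The sign patterns with a given sum then form an antichain. By Sperner's theorem, for even $D$ the only antichain of maximum size is the middle layer, which forces the $c_j$ to be equal.

For large $d$ we need one more estimate, similar to ones used in \cite{KZ,PSZ}.

\begin{lemma}\label{lem:unity}
Let $k\ge2$. Suppose that $x$ has two nonzero coordinates whose ratio $t$ is not a root of unity of degree less than $k$ over $\mathbb Q$. Then $\rho(x)\lesssim_k d^{-k/2}$.
\end{lemma}

\begin{proof}
By conditioning on the other coefficients, we have $\rho(x)\le Q[Y]$, where $Y=\sum_{j=0}^d\pm t^j$. We may assume that $d\ge2k$.

We use a Hal\'asz-type inequality of Ferber, Jain and Zhao~\cite{FJZ}. It says that if a list of real vectors can be partitioned into an even number $h$ of groups, each spanning a space of dimension at least $k$, then their random signed sum has point probabilities at most $b_h^k$. Suppose that $1,t,\dots,t^{k-1}$ are linearly independent over $\mathbb Q$. Write $1,t,\dots,t^d$ in a basis of their $\mathbb Q$-span, and split them into $h=2\lfloor d/(2k)\rfloor$ groups of at least $k$ consecutive powers. We obtain $Q[Y]\lesssim_k d^{-k/2}$.

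Otherwise $t$ is algebraic of degree less than $k$, and so is not a root of unity. If $t$ is not an algebraic integer, then it is not a root of a nonzero polynomial with coefficients in $\{0,\pm1\}$, so $Q[Y]=2^{-d-1}$. Suppose finally that $t$ is an algebraic integer. Only finitely many algebraic integers of degree less than $k$ have all their conjugates of modulus at most $2$. By Kronecker's theorem, there is therefore an integer $L=L(k)$ such that some conjugate of $t^L$ has modulus at least $2$. The signed sums of $1,t^L,t^{2L},\dots$ are then distinct, so $Q[Y]\le2^{-d/L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Points with $|x|=1$ are never zeros of $f$.

\medskip\noindent\textbf{Step 1: Fixed degree.}
We compute the constants in Corollary~\ref{cor:asymptotic}. If $d$ is odd, then $D_2=d+1$ is even. By Fact~\ref{fact:erdos}, we have $\beta=b_{d+1}$, and the maximisers are the points $e_i\pm e_j$.

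Let $d=2$. No two of the four polynomials $t^2\pm t\pm1$ have a common root, so a point with $|x|=2$ is a zero of $f$ with probability at most $1/4$. Since $D_3=6$, Fact~\ref{fact:erdos} shows that $\beta=b_6=5/16$, and that the maximisers are the points $e_i\pm e_j\pm e_k$.

In both cases distinct maximisers give distinct events, because the sign vectors with sum zero span a hyperplane. So $(a,s)=(2,2)$ for odd $d$, and $(a,s)=(4,3)$ for $d=2$. Corollary~\ref{cor:asymptotic} also gives an exponential bound for every fixed $d$. It remains to treat $d\to\infty$, uniformly in $n\ge2$.

\medskip\noindent\textbf{Step 2: Large degree.}
Call the $n(n-1)$ points $e_i\pm e_j$ with $i<j$ \emph{special}. Every other point satisfies $\Pr[f(x)=0]\le C/d$ for an absolute constant $C\ge1$. This follows from \eqref{eq:LO} when $|x|\ge3$, and from Lemma~\ref{lem:unity} with $k=2$ when $|x|=2$. We claim that for large $d$,
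\begin{equation}\label{eq:nonspecial}
\Pr[\text{there is a non-special common zero}]\le d^{-3n/5}.
\end{equation}

By Fact~\ref{fact:D}, we can fix $K\ge K_0$ with $D_K\ge d^{3000}$ for all $d$. If $n\ge10K$, then Theorem~\ref{thm:main} and \eqref{eq:sparse} bound the probability in \eqref{eq:nonspecial} by
\[
d^{-n}+K4^nd^K(C/d)^{n-K}\le d^{-n}+K(4C)^nd^{-4n/5},
\]
which suffices. If $n<10K$, then Lemma~\ref{lem:unity} with $k=40K$ shows that all but $O(1)$ points satisfy $\rho(x)\lesssim d^{-20K}$. By Proposition~\ref{prop:easy}, these points contribute $O(d^{n-1-20K})=O(d^{-n})$. The $O(1)$ remaining non-special points also contribute $O(d^{-n})$. This proves \eqref{eq:nonspecial}.

If $d$ is even, then special points are never zeros. If $d$ is odd, then each of them is a common zero with probability $b_{d+1}^n$. Two distinct special points are both zeros of $f$ with probability $O(1/d)$. Indeed, if they have the same support, then two disjoint sums of $(d+1)/2$ signs must vanish. If they have different supports, then each value involves $d-1$ signs that do not appear in the other. So, for odd $d$, the Bonferroni inequalities give
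\[
\big|P_{n,d}-n(n-1)b_{d+1}^n\big|\le d^{-3n/5}+n^4\big(O(1/d)\big)^n.
\]
Since $b_{d+1}$ has order $d^{-1/2}$, the right-hand side is $o(b_{d+1}^n)$ as $d\to\infty$, uniformly in $n\ge2$. Together with \eqref{eq:nonspecial} and Step~1, this proves all the assertions.
\end{proof}

\section{A tangency bound}

In this section we prove Theorem~\ref{thm:bezout}. The first lemma is a version of the tangency bound of Ellenberg, Solymosi and Zahl~\cite{ESZ}. Our curves have exponentially large degree, so we need explicit dependence on that degree. We therefore include a proof, following their method.

\begin{lemma}\label{lem:tangency}
Let $\Gamma$ be an irreducible projective curve of degree $e$, put $B=4de^2$, and let $h_1,\dots,h_M$ be forms of degree $d$. Suppose that for each $i$ there are $T$ distinct smooth points of $\Gamma$, at each of which some difference $(h_i-h_j)|_\Gamma$ vanishes to finite order at least $2$. Then $T\le B^{3/2}M^{1/2}$.
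\end{lemma}

\begin{proof}
Choose general linear forms $\lambda_0,\lambda_1$, and put $t=\lambda_1/\lambda_0$. At each of the finitely many given points $x$, we then have $\lambda_0(x)\ne0$, and $t-t(x)$ is a local coordinate on $\Gamma$. Regard $t$, $y_i=h_i/\lambda_0^d$ and $y_i'=\mathrm dy_i/\mathrm dt$ as rational functions on the normalisation of $\Gamma$, whose genus $\gamma$ is at most $(e-1)(e-2)/2$.

Count zeros and poles with multiplicity. The functions $t$ and $y_i$ have at most $e$ and $de$ poles, respectively. The differential $\mathrm dy_i$ has at most $2de$ poles, and $\mathrm dt$ has at most $2\gamma-2+2e\le e^2$ zeros. So $t,y_i,y_i'$ have at most $e+3de+e^2\le B$ poles in total.

Put $E=\lfloor\sqrt{MB}\rfloor$, and consider polynomials $R$ in three variables with degree at most $E$ in each. The function $R(t,y_i,y_i')$ is either identically zero or has at most $BE$ zeros. So we can force it to be zero using $BE+1$ linear conditions on $R$. As $(E+1)^3>M(BE+1)$, there is a nonzero $R$ with $R(t,y_i,y_i')\equiv0$ for all $i$. Choose one of minimum total degree, and suppose for a contradiction that $T>BE$.

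Let $x$ be one of the points given for $i$, with corresponding index $j$. The triples $(t,y_i,y_i')$ and $(t,y_j,y_j')$ agree at $x$. Near $x$ we can therefore write
\[
0=R(t,y_i,y_i')-R(t,y_j,y_j')=(y_i-y_j)\,u+(y_i'-y_j')\,w,
\]
where $u$ and $w$ are regular at $x$, and $u(x)$ and $w(x)$ are the values of $\partial_2R$ and $\partial_3R$ at this common triple. Since $y_i'-y_j'$ vanishes to lower order than $y_i-y_j$, we have $w(x)=0$.

Thus $\partial_3R(t,y_i,y_i')$ has more than $BE$ zeros, and so vanishes identically, for every $i$. By minimality $\partial_3R=0$. We may now take $w\equiv0$ above, which gives $u\equiv0$, and the same argument shows that $\partial_2R=0$. So $R$ is a nonzero polynomial in one variable with $R(t)\equiv0$. This is impossible, because $t$ is nonconstant.
\end{proof}

We turn this into a probability bound by splitting $f$ into two independent parts. Recall that $N=D_n$.

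\begin{lemma}\label{lem:random-tangency}
Let $\Gamma\subseteq\PP^{n-1}$ be an irreducible curve of degree $e$, and let $0<\tau<1/4$. The probability that $f|_\Gamma$ vanishes to order at least $2$ at some smooth point $x\in\Gamma$ with $\rho(x)\le\tau$ is $O(N(de)^3\tau^{1/6})$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has a point with $\rho(x)\le\tau$. Then $f|_\Gamma\equiv0$ has probability at most $\tau$, so it suffices to consider zeros of finite order.

Order the monomials, and write $f=u_\nu+v_\nu$, where $u_\nu$ is the sum of the first $\nu$ terms. Put $\sigma=2\sqrt\tau$. Let $U_\nu$ be the set of smooth points $x\in\Gamma$ with $Q[u_\nu(x)]\le\sigma$ and $Q[v_\nu(x)]\le\sigma$. The sets $U_1,\dots,U_N$ cover all the smooth points with $\rho(x)\le\tau$. To see this, take the first $\nu$ with $Q[u_\nu(x)]\le\sqrt\tau$, and use the inequality $Q[X+Y]\ge Q[X]Q[Y]$ for independent $X,Y$. It gives $Q[u_\nu(x)]\ge\sqrt\tau/2$, and then $Q[v_\nu(x)]\le\tau/Q[u_\nu(x)]\le\sigma$.

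Fix $\nu$, and let $\delta$ be the probability that $f|_\Gamma$ has a zero of finite order at least $2$ in $U_\nu$. Take independent copies $u^1,\dots,u^M$ of $u_\nu$ and $v^1,\dots,v^M$ of $v_\nu$. Form a bipartite graph on $2M$ vertices, representing the forms $u^i$ and $-v^j$, with an edge whenever $u^i+v^j$ has such a zero. Label this edge with one such zero, chosen as a function of $(u^i,v^j)$. The expected number of edges is $\delta M^2$.

Two given potential edges with a common vertex are both present and have the same label with probability at most $\sigma$. Indeed, once the first edge and its label $x\in U_\nu$ are revealed, the third form must take a prescribed value at $x$. There are at most $M^3$ such pairs. Deleting one edge from each pair with equal labels, we find an outcome with at least $\delta M^2-\sigma M^3$ edges, in which the edges at each vertex have distinct labels.

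By Lemma~\ref{lem:tangency}, every subgraph of this graph has a vertex of degree at most $B^{3/2}(2M)^{1/2}$. So there are at most $B^{3/2}(2M)^{3/2}$ edges, and
\[
\delta\le3B^{3/2}M^{-1/2}+\sigma M.
\]
Taking $M=\lceil\sigma^{-2/3}\rceil$ gives $\delta\lesssim(de)^3\tau^{1/6}$. Summing over $\nu$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
Put $\tau=d^{-42n}$ and $U=\{x\in\PP^{n-1}:\rho(x)\le\tau\}$. A point lies outside $U$ exactly when more than $\tau2^N$ of the $2^N$ sign forms take a common value there. So $U$ is Zariski open.

\medskip\noindent\textbf{Step 1: All the common zeros lie in $U$.}
Let $K=K_0$, and let $n_0$ be a sufficiently large absolute constant. Suppose that $n\ge n_0$. Then $N^{-n}\le\tau$ by Fact~\ref{fact:D}. By Proposition~\ref{prop:structured}, a common zero outside $U$ with $|x|\ge K$ exists with probability at most $d^{-n/2500}$. By Fact~\ref{fact:erdos}, every point satisfies $\Pr[f(x)=0]\le d^{-1/2}$. So \eqref{eq:sparse} bounds the probability of a common zero with $|x|<K$ by
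\[
Kn^{2K}d^Kd^{-(n-K)/2}\le d^{-n/3}.
\]

Suppose instead that $n<n_0$. We may then assume that $d$ is large. By Lemma~\ref{lem:unity} with $k=100n_0$, only $O(1)$ points lie outside $U$, and each is a zero of $f_1$ with probability at most $d^{-1/2}$. In either case, all the common zeros lie in $U$ with probability $1-O(d^{-cn})$.

\medskip\noindent\textbf{Step 2: Reducing to curves.}
We choose linear subspaces $\PP^{n-1}=L_{n-1}\supset\dots\supset L_0$ with $\dim L_j=j$, as follows. Given $L_j$ and an outcome of $f_1,\dots,f_{j-1}$, let $Y$ be the common zero set of these forms in $L_j$. Let $\Sigma\subseteq Y$ be the closed subset where their differentials along $L_j$ are linearly dependent. A general hyperplane in $L_j$ meets $\Sigma\cap U$ whenever this set is infinite. There are only finitely many outcomes, so we can fix one hyperplane $L_{j-1}$ that works for all of them.

Let $\mathcal B_j$ be the event that $f_1,\dots,f_j$ have a common zero in $L_j\cap U$ at which their differentials along $L_j$ are linearly dependent. The event $\mathcal B_0$ is empty.

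Condition on an outcome of $f_1,\dots,f_{j-1}$ for which $\mathcal B_{j-1}$ fails. Then $\Sigma\cap U$ is finite, by the choice of $L_{j-1}$. Every component of $Y$ has dimension at least $1$, and $Y$ is a smooth curve away from $\Sigma$. So every component $\Gamma$ that meets $U$ is a curve not contained in $\Sigma$. These curves have total degree at most $d^{j-1}$. On each of them, some maximal minor of the Jacobian matrix is not identically zero, and this minor has degree at most $nd$. By B\'ezout's inequality, $|\Sigma\cap U|\le nd^n$.

\medskip\noindent\textbf{Step 3: Excluding tangencies.}
Under this conditioning, $\mathcal B_j$ can only occur in two ways. Either $f_j$ vanishes at a point of $\Sigma\cap U$, or, for one of the curves $\Gamma$, the restriction $f_j|_\Gamma$ vanishes to order at least $2$ at a smooth point in $U$. By Lemma~\ref{lem:random-tangency} and the bound $N\le(d+1)^{n-1}\le d^{2n}$, we obtain
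\[
\Pr[\mathcal B_j\setminus\mathcal B_{j-1}]\lesssim nd^n\tau+Nd^{3n}\tau^{1/6}\lesssim d^{-2n}.
\]
Summing over $j$ gives $\Pr[\mathcal B_{n-1}]\lesssim d^{-n}$. Together with Step~1, this shows that with probability $1-O(d^{-cn})$ the $n-1$ hypersurfaces meet transversally at every common point. By B\'ezout's theorem, they then have exactly $d^{n-1}$ common points.
\end{proof}

\end{document}
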